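\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}

\title[The long-time tail of the Lorentz gas]{Derivation of the long-time tail of the velocity autocorrelation from the planar Lorentz model at low density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a point particle moving in the plane among fixed hard disks of radius $\ep$, with Poisson distributed centers and mean free time one. According to the linear Boltzmann equation, its velocity autocorrelation function equals $e^{-4t/3}$. In 1971 Ernst and Weijland predicted that recollisions replace this exponential by a negative algebraic tail. We prove their prediction, with their constant, on a polynomially long time interval: for $|\log\ep|\le t\le\ep^{-\delta}$ the autocorrelation function of the mechanical system is $-\frac{\ep}{2\pi t^2}(1+O(1/t))$. We also find the tails of all higher angular harmonics. The proof is constructive. We show that, up to an error much smaller than $\ep$, the events which break the Markov property occur one at a time, and we then compute their effect.
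\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a point particle move with unit speed in the plane and be reflected elastically by fixed disks of radius $\ep$. The centers of the disks form a Poisson process of intensity
\[
\mu_\ep=\frac1{2\ep},
\]
so that the particle has on average one collision per unit time. We write $X(t)$ and $V(t)$ for its position and velocity. The subject of this paper is the velocity autocorrelation function
\begin{equation}\label{vacf}
C_\ep(t)=\EE[V(0)\cdot V(t)].
\end{equation}

As $\ep\to0$ the motion converges to a Markovian random flight, whose law solves the linear Boltzmann equation. This was proved by Gallavotti \cite{G} and extended in \cite{S,BBS}. For the random flight the autocorrelation is $e^{-4t/3}$ and the diffusion coefficient is $D=3/8$.

It has long been believed that this exponential decay is an artifact of the limit. Alder and Wainwright \cite{AW} observed algebraic tails in simulations of hard disks and spheres, and Dorfman and Cohen \cite{DC} explained them by ring collisions. For the Lorentz model, Ernst and Weijland \cite{EW} analyzed the ring events of \cite{LW} and predicted a negative tail proportional to $t^{-d/2-1}$ in dimension $d$. In the plane, and in our units, their low density formula reads
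\begin{equation}\label{EWf}
C_\ep(t)\simeq-\frac{\ep}{2\pi t^2}.
\end{equation}
We refer to \cite{vB} for a review and to \cite{AA,HF} for numerical studies.

A rough computation explains \eqref{EWf}. The probability density for the random flight to be back at its starting point at time $t$ is about $(4\pi Dt)^{-1}$. A flight which comes back has to undo its initial displacement, and its final velocity has conditional mean about $-DV(0)/t$. The product of these two factors is $-1/(4\pi t^2)$. If we multiply by the diameter $2\ep$ of the disk which is met again, we find \eqref{EWf}.

To our knowledge, no algebraic tail has been proved for this model in any range of the parameters. The quantitative results on the kinetic limit, such as \cite{BNPP} and, in three dimensions, \cite{LT}, are based on upper bounds for the probability of recollisions and similar events. They reach long times, but their error terms are larger than the tail. For periodic arrays of disks, correlations decay exponentially when the horizon is finite \cite{BDL}; when it is infinite they decay slowly because of open corridors \cite{BBM}, which is a different mechanism. The exponent $d/2+1$ is known as a rate of decay for random walks among random conductances \cite{GNO}, where the dynamics is stochastic from the start.

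In this paper we prove \eqref{EWf} for $|\log\ep|\le t\le\ep^{-\delta}$, where $\delta>0$ is a constant. The statement concerns the function \eqref{vacf} itself, and not a coefficient in its density expansion. It shows that $C_\ep$ becomes negative after about $\frac34|\log\ep|$ mean free times and then follows a power law. We do not treat the limit $t\to\infty$ at fixed $\ep$.

Our starting point is the approach of Marcozzi and Nota \cite{MN} to the Lorentz model in a magnetic field, which builds on \cite{G,DP}. They describe the trajectory by collision times and impact parameters, list the pathological configurations which carry memory, and decide whether memory survives by estimating each family explicitly. A recollision is estimated by freezing all the variables but one flight time, so that two rigid branches slide against each other. Nearly parallel branches are treated apart, by integrating over an impact parameter. We use these estimates twice in succession, to show that two independent pathologies have probability $O(\ep^{1+\beta})$ with $\beta>0$. The effect of a single pathology can then be computed. It is convenient to write Gallavotti's change of variables as a coupling, in the form due to Lutsko and T\'oth \cite{LT}.

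Two difficulties have to be overcome. First, the tail is much smaller than the total probability of the pathologies. Short loops alone have probability of order $\ep|\log\ep|$ per collision, so they cannot be discarded, and we must show that their effect decays exponentially in $t$. Second, short loops are not isolated events. With probability of order $\ep$ the particle bounces many times between two neighboring disks, and it might then retrace its whole past. To exclude this we use the dispersing property of the disks.

The paper is organized as follows. Section \ref{sec:model} contains the model and the results. In Section \ref{sec:proofs} we reduce the results to three propositions. The first of them, on the control of the pathological sets, is proved in Section \ref{sec:pat}, and the other two in Section \ref{sec:loops}. The appendices deal with scattering by one or two disks and with the return density of the random flight.

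\section{The model and main results}\label{sec:model}

We identify $\R^2$ with $\mathbb C$ and denote by $S_1$ the unit circle. Our assumptions are the following.
\begin{itemize}
\item[$A1)$] The centers of the disks form a Poisson process of intensity $\mu_\ep=1/(2\ep)$, conditioned to have no point at distance less than $\ep$ from the origin. The disks have radius $\ep$ and may overlap.
\item[$A2)$] The particle starts from the origin with a velocity $v_0$ which is uniform on $S_1$ and independent of the disks. It moves freely between specular reflections.
\end{itemize}
It is a standard consequence of the invariance of the Liouville measure that $(X(t),V(t))$ is almost surely defined for all times and that $V$ is a stationary process.

\begin{theorem}\label{th:1}
Under assumptions $A1)$--$A2)$ there are $\delta,C>0$ such that, for $\ep$ small enough and $1\le t\le\ep^{-\delta}$,
\begin{equation}\label{main1}
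\Big|C_\ep(t)-e^{-4t/3}+\frac{\ep}{2\pi t^2}\Big|\le C\ep\big(t^{-3}+|\log\ep|\,e^{-t/4}\big).
\end{equation}
In particular, uniformly for $|\log\ep|\le t\le\ep^{-\delta}$,
\begin{equation}\label{main2}
C_\ep(t)=-\frac{\ep}{2\pi t^2}\Big(1+O\Big(\frac1t\Big)\Big).
\end{equation}
\end{theorem}

The second result concerns the other functions of the velocity. For an integer $m\ge1$ we set
\[
C_\ep^{(m)}(t)=\EE\big[(\bar v_0V(t))^m\big],\qquad
\gamma_m=\frac{4m^2}{4m^2-1},\qquad
a_m=\frac{(-1)^m\,m!}{2\pi\,4^m(\gamma_1\cdots\gamma_m)^2}\Big(\frac83\Big)^{m+1}.
\]
The function $C_\ep^{(m)}$ is real by reflection symmetry, and $C^{(1)}_\ep=C_\ep$.

\begin{theorem}\label{th:2}
Under assumptions $A1)$--$A2)$, for every $m\ge1$ there are $\delta,C>0$ such that, for $\ep$ small enough and $1\le t\le\ep^{-\delta}$,
\[
\Big|C^{(m)}_\ep(t)-e^{-\gamma_mt}-\frac{a_m\,\ep}{t^{m+1}}\Big|\le C\ep\big(t^{-m-2}+|\log\ep|\,e^{-t/4}\big).
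\]
\end{theorem}

\begin{remark}
By \eqref{main1}, for every $\kappa>0$ and $\ep$ small, $C_\ep$ is positive on $[1,\frac34|\log\ep|]$ and negative on $[(\frac34+\kappa)|\log\ep|,\ep^{-\delta}]$. The second derivative of $\EE|X(t)|^2$ is $2C_\ep(t)$. Hence the mean square displacement is strictly concave on the latter interval, whereas that of the random flight is convex at all times.
\end{remark}

\begin{remark}
In terms of the reduced density $n^*=\mu_\ep\ep^2$ the tail is $-n^*/(\pi t^2)$, the usual form of the Ernst--Weijland law. The exponent $\delta$ given by the proof is small, and we have not tried to optimize it. In three dimensions the predicted tail is of order $\ep^2$. Clusters of three scatterers would then have to be controlled, and our proof does not cover that case.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{The mechanical process and the random flight}

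For $v\in S_1$ and $p\in(-1,1)$ let
\[
\nu(v,p)=e^{i\arcsin p}\,v,\qquad \zeta(p)=-e^{2i\arcsin p}.
\]
A particle at $x$ with velocity $v$ hits the disk of center $c=x+\ep\nu(v,p)$ with impact parameter $\ep p$, and leaves it with velocity $\zeta(p)v$. If $x=x(s)$ runs along a straight line with velocity $v$, the map $(s,p)\mapsto c$ is injective and
\begin{equation}\label{jac}
dc=\ep\,dp\,ds.
\end{equation}
When $p$ is uniform, the argument $\theta$ of $\zeta(p)$ has density $\frac14|\sin(\theta/2)|$, and $\EE[\zeta(p)^m]=1-\gamma_m$.

Let $0=\tau_0<\tau_1<\tau_2<\cdots$ be a Poisson process of rate one, and let $p_1,p_2,\dots$ be independent and uniform in $(-1,1)$. We call $(\tau_k,p_k)$ the $k$-th \emph{mark}, and we put $\ell_k=\tau_{k+1}-\tau_k$. From the marks we build a process $(X,V)$, which starts from $(0,v_0)$ with no disk present. At time $\tau_k$ the mark proposes the open disk of center $X(\tau_k)+\ep\nu(V(\tau_k^-),p_k)$. If this disk meets $X([0,\tau_k])$, the mark is \emph{rejected} and nothing happens. Otherwise the mark is \emph{accepted}: the disk stays in place forever and the particle is reflected by it. Between two marks the particle performs the billiard motion among the disks already in place. A reflection at such a time is called a recollision.

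\begin{lemma}[cf.\ \cite{G,LT}]\label{lem:law}
The process just constructed has the law of the process defined by $A1)$--$A2)$.
\end{lemma}

\begin{proof}
Consider the process of Section \ref{sec:model}, and let $U_t$ be the open $\ep$-neighborhood of $X([0,t])$. Let $b_1,\dots,b_Q$ be the centers of the disks hit up to time $t$, in the order of their first visits. They determine the trajectory, and the only condition on the other centers is that they avoid $U_t$. So they have the law $\mu_\ep^Qe^{-\mu_\ep|U_t\setminus U_0|}db_1\cdots db_Q$. We pass to the times $s_i$ and the parameters $q_i\in(-1,1)$ of the first visits, by means of \eqref{jac}. Let $\chi(s,p)$ be the indicator that a mark $(s,p)$ would be accepted. Each point of $U_t\setminus U_0$ comes within distance $\ep$ of the particle for the first time exactly once, so \eqref{jac} also gives $|U_t\setminus U_0|=\ep\int_0^t\int\chi\,dp\,ds$. The law of the first visits is therefore
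\[
\exp\Big(-\frac12\int_0^t\!\!\int_{-1}^1\chi\,dp\,ds\Big)\prod_{i=1}^Q\chi(s_i,q_i)\,\frac{ds_i\,dq_i}{2}.
\]
This is the law of the accepted marks.
\end{proof}

The \emph{random flight} $(Y,W)$ is built from the same marks by accepting all of them and ignoring all disks. Explicitly,
\[
x_0=0,\qquad x_{k+1}=x_k+\ell_kv_k,\qquad v_k=\zeta(p_k)v_{k-1},\qquad c_k=x_k+\ep\nu(v_{k-1},p_k),
\]
with $Y(\tau_k)=x_k$ and $W=v_k$ on $[\tau_k,\tau_{k+1})$. We denote by $\Sigma_k=[x_k,x_{k+1}]$ the $k$-th flight, by $\Lambda_k$ the line containing it, and by $B_k$ the open disk of center $c_k$ and radius $\ep$. We set $B_0=\emptyset$. For $s\le t$,
\begin{equation}\label{markov}
\EE\big[W(t)^m\,\big|\,v_0,\text{ marks up to time }s\big]=W(s)^m e^{-\gamma_m(t-s)},
\end{equation}
and the same holds at stopping times.

We say that a flight \emph{enters} a disk if it crosses its boundary inwards. For $0\le j<k$ we have two pathological events.
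\begin{itemize}
\item[i)] \textbf{Recollision} $R_{jk}$: the flight $\Sigma_k$ enters $B_j$.
\item[ii)] \textbf{Interference} $I_{jk}$: the flight $\Sigma_j$ enters $B_{k+1}$.
\end{itemize}
We call $k$ the \emph{step} and $k-j$ the \emph{span} of the event. If none of the disks contains $x_0$, then $X$ and $Y$ agree until the first pathological event. Events of span one are called \emph{direct}. We put $D_k=R_{k-1,k}\cup I_{k-1,k}$ and $D_0=\emptyset$.

Let $\cE$ be the family formed by the events $D_k\setminus D_{k-1}$, which have step $k$ and span one, and by the events $R_{jk}$ and $I_{jk}$ with $k-j\ge2$. On each $A\in\cE$ of step $k$ we define a \emph{corrected flight}, with velocity $W^A$. It coincides with $(Y,W)$ up to time $\tau_k$ and continues as follows.
\begin{itemize}
\item If $A=R_{jk}$, it is reflected at the point where $\Sigma_k$ enters $B_j$.
\item If $A=I_{jk}$, it ignores the mark $k+1$.
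\item If $A=D_k\setminus D_{k-1}$, it performs the billiard motion among $B_{k-1}$ and $B_k$, and it rejects the marks whose proposed disk meets $\Sigma_{k-1}$. This lasts until it accepts a mark, or until time $\tau_k+\ell_{k-1}+1$ if that comes first. If the two-disk motion is not well defined, we make no correction.
\end{itemize}
After the correction, the flight accepts all marks and ignores all disks. We set
\[
\Phi_A(t)=\EE\big[\mathbf 1_A\,\bar v_0^{\,m}\big(W^A(t)^m-W(t)^m\big)\big].
\]
Only steps with $\tau_k\le t$ contribute, so $\sum_A\Phi_A(t)$ converges absolutely.

\subsection{Proof of Theorems \ref{th:1} and \ref{th:2}}

The first ingredient says that one correction is enough.

\begin{proposition}\label{prop:1}
There is $\delta_0>0$ such that, for $\ep$ small enough and $t\le\ep^{-\delta_0}$,
\[
\Big|C_\ep^{(m)}(t)-e^{-\gamma_mt}-\sum_{A\in\cE}\Phi_A(t)\Big|\le\ep^{1+1/200}.
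\]
\end{proposition}

The proof is given in Section \ref{sec:pat}. From now on $r=18$. We call $A\in\cE$ \emph{short} if its span is less than $r$, and \emph{long} otherwise. The next two statements are proved in Section \ref{sec:loops}.

\begin{proposition}\label{prop:2}
For $\ep$ small enough and all $t\ge0$,
\[
\Big|\sum_{A\ \mathrm{short}}\Phi_A(t)\Big|\le C\ep|\log\ep|\,e^{-t/4}.
\]
\end{proposition}

\begin{proposition}\label{prop:3}
For all $t\ge1$,
\[
\Big|\sum_{A\ \mathrm{long}}\Phi_A(t)-\frac{a_m\,\ep}{t^{m+1}}\Big|\le C\big(\ep\,t^{-m-2}+\ep^2\big).
\]
\end{proposition}

Take $\delta=\min\{\delta_0,\frac{1}{200(m+2)}\}$. Then $\ep^{1+1/200}\le\ep t^{-m-2}$ for $t\le\ep^{-\delta}$, and the three propositions give Theorem \ref{th:2}. Since $\gamma_1=4/3$ and $a_1=-1/(2\pi)$, the case $m=1$ is \eqref{main1}. For $t\ge|\log\ep|$ we have $e^{-4t/3}\le\ep e^{-t/3}$ and $|\log\ep|e^{-t/4}\le te^{-t/4}$, and \eqref{main2} follows. \qed

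\section{Proof of Proposition \ref{prop:1}}\label{sec:pat}

We set
\[
n=\lceil\ep^{-2\delta_0}\rceil,\qquad \eta=\ep^{1/50}.
\]
We write $a\lesssim b$ if $a\le Cn^Cb$ for small $\ep$, with an absolute constant $C$. This notation absorbs powers of $|\log\ep|$ and sums over indices up to $n$. The exponent $\delta_0$ is chosen last, so small that the finitely many factors $Cn^C$ which appear below are at most $\eta^{-1/20}$.

An event is \emph{negligible} if its probability is $\lesssim\ep\eta^{1/3}$. The event that $\tau_n\le t$, or that $\ell_j>n$ for some $j\le n$, has probability smaller than any power of $\ep$, and we discard it. The points $x_0,\dots,x_{n+1}$ then have mutual distances at most $2n^2$. Throughout the section $k\le n$.

For unit vectors, $|u\wedge w|$ is the absolute value of the sine of their angle. We call $u$ and $w$ \emph{transversal} if $|u\wedge w|\ge\eta^3$.

\subsection{Control of the pathological sets}

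We reveal the variables in the order $v_0,\ell_0,p_1,\ell_1,p_2,\dots$. Let $\F_k^-$ be generated by those up to $\ell_{k-1}$, and $\F_k$ by those up to $p_k$ (up to $v_0$ if $k=0$). Thus $\F_k^-$ determines $x_k$, while $\F_k$ also determines $v_k$ and $c_k$. Given $\F_k^-$, the direction $v_k$ has density at most $1/4$, and therefore $x_{k+1}$ has density at most
\begin{equation}\label{dens}
\frac{e^{-|y-x_k|}}{4|y-x_k|}.
\end{equation}

\begin{lemma}\label{lem:basic}
Let $0\le j<k$ and $0<\rho\le1/2$, and let $\Lambda$ be an $\F_k^-$-measurable line. Then
\begin{align}
\PP\big(\dist(x_j,\Lambda_k)\le\rho\,\big|\,\F_k^-\big)&\le C\min\{1,\rho/|x_k-x_j|\},\label{b1}\\
\EE\big[\min\{1,\rho/|x_k-x_j|\}\,\big|\,\F_{k-1}\big]&\le C\rho|\log\rho|,\label{b2}\\
\PP\big(\dist(x_{k+1},\Lambda)\le\rho\,\big|\,\F_k^-\big)&\le C\rho|\log\rho|,\label{b3}\\
\EE\,|x_k-x_j|^{-3/2}&\le C\qquad\text{if }k-j\ge2.\label{b4}
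\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{b1} holds because $v_k$ has a bounded density. To get \eqref{b3} we integrate \eqref{dens} over a strip. For \eqref{b2} we freeze everything but the flight time $\ell_{k-1}$. We have $|x_k-x_j|\ge|\ell_{k-1}-l|$ for an $\F_{k-1}$-measurable number $l$, and we integrate over $\ell_{k-1}$. Finally, \eqref{dens} gives $\EE[|x_k-x_j|^{-3/2}|\F_{k-1}^-]\le C|x_{k-1}-x_j|^{-1/2}$. The integral of the right-hand side over $\ell_{k-2}$ is bounded, which proves \eqref{b4}.
\end{proof}

The pathological events are contained in the following \emph{starred events} of step $k$ and span $k-j$:
\[
R^*_{jk}=\{\dist(x_j,\Lambda_k)\le2\ep\}\in\F_k,\qquad
I^*_{jk}=\{\dist(x_{k+1},\Lambda_j)\le2\ep\}\in\F_{k+1}^-.
\]
Let $J_k$ be the union of all the starred events of step $k$, and let $J_k'$ be the union of all of them except $R^*_{k-1,k}$. From \eqref{b1}--\eqref{b3} we obtain
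\begin{equation}\label{prod}
\PP(J_k\cap E)\lesssim\ep\,\PP(E)\qquad\text{for }E\in\F_{k-1}.
\end{equation}
From \eqref{b1}, \eqref{b3}, \eqref{b4} and H\"older's inequality we obtain
\begin{equation}\label{holder}
\PP(J_k'\cap E)\lesssim\ep\,\PP(E)^{1/3}\qquad\text{for }E\in\F_k^-.
\end{equation}

We apply these bounds to two degenerate events. Let $N_k\in\F_{k-1}$ be the event that, for some $j<l\le k-1$, one of the following holds:
\[
|v_j\wedge v_l|<\eta;\qquad \dist(x_j,\Lambda_l)<\eta;\qquad j\le l-2\ \text{ and }\ \dist(x_l,\Lambda_j)<\eta.
\]
Let $M_k\in\F_k^-$ be the event that $\ell_{k-1}<\eta$, or that $x_k$ is within distance $\eta$ of one of the following lines:
\begin{itemize}
\item the line through $x_i$ parallel to $v_j$, with $i,j\le k-2$;
\item the line through $x_i$ and $x_j$, with $i<j\le k-2$.
\end{itemize}
The lines $\Lambda_0,\dots,\Lambda_{k-2}$ are among them. By Lemma \ref{lem:basic}, $\PP(N_k)+\PP(M_k)\lesssim\eta$. Outside $N_k$ the points $x_0,\dots,x_k$ have mutual distances at least $\eta$, with the possible exception of the pair $x_{k-1},x_k$.

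\begin{lemma}\label{lem:geom}
Outside a negligible event, none of the disks $B_1,\dots,B_{n+1}$ contains $x_0$, and the following holds for every $k\le n$ such that $J_k$ occurs.
\begin{itemize}
\item[a)] $N_k$ does not occur. If $J_k'$ occurs, then $M_k$ does not occur.
\item[b)] If $\ell_{k-1}>\ep\eta^{-3}$, then $v_k$ is transversal to $v_0,\dots,v_{k-2}$.
\item[c)] If a starred event of step $k$ and span at least two occurs, then $v_k$ is transversal to $v_0,\dots,v_{k-1}$, and no other starred event of step $k$ occurs.
\item[d)] If an event of $\cE$ of step $k$ occurs, then no pathological event of smaller step occurs.
\end{itemize}
\end{lemma}

\begin{proof}
We always have $x_0\notin B_1$. For $l\ge2$, \eqref{b4} gives $\PP(x_0\in B_l)\le C\ep^{3/2}$. Part a) follows from \eqref{prod} and \eqref{holder}, and we assume it from now on. In the situation of c) it implies $\ell_{k-1}\ge\eta$.

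\emph{Transversality.} Suppose that $\ell_{k-1}>\ep\eta^{-3}$ and that $|v_k\wedge v_j|<\eta^3$ for some $j\le k-1$. The latter event has probability $\lesssim\eta^3$. We go through the starred events which may accompany it.
\begin{itemize}
\item $I^*_{ik}$ with $i\ne j$. Since $|v_i\wedge v_j|\ge\eta$, we have $|v_k\wedge v_i|\ge\eta/2$. Hence $\ell_k$ is confined to an interval of length $C\ep/\eta$. The total probability is $\lesssim\ep\eta^2$.
\item $I^*_{jk}$, or $R^*_{ik}$ with $i\le k-2$, in the case $j\le k-2$. Then $x_k$ is at distance $\lesssim\eta^3$ from the line parallel to $v_j$ through $x_j$, respectively through $x_i$. So $M_k$ occurs, contrary to a).
\item $R^*_{ik}$ with $i\le k-2$, in the case $j=k-1$. Then $\dist(x_i,\Lambda_{k-1})\lesssim\eta^3$. So $N_k$ occurs, contrary to a).
\item $R^*_{k-1,k}$, in the case $j\le k-2$. Then $|v_k\wedge v_{k-1}|\le2\ep/\ell_{k-1}<2\eta^3$, so that $|v_{k-1}\wedge v_j|<3\eta^3$. Again $N_k$ occurs.
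\end{itemize}
The only case left is $j=k-1$ together with starred events of span one. This proves b) and the first assertion of c).

\emph{Uniqueness.} Suppose that two starred events of step $k$ occur, one of which has span at least two. We may assume that $v_k$ is transversal to $v_0,\dots,v_{k-1}$.
\begin{itemize}
\item $R^*_{ik}$ and $I^*_{jk}$. The first event belongs to $\F_k$ and has probability $\lesssim\ep$. The second confines $\ell_k$ to an interval of length $C\ep/\eta^3$. The product is negligible.
\item $R^*_{ik}$ and $R^*_{jk}$ with $i<j$. If $j=k-1$, then $|v_k\wedge v_{k-1}|\le2\ep/\eta$, which contradicts transversality. If $j\le k-2$, then $\Lambda_k$ passes within $2\ep$ of two points at distance at least $\eta$. So $x_k$ is at distance $\lesssim\ep/\eta$ from the line through them, and $M_k$ occurs.
\item $I^*_{ik}$ and $I^*_{jk}$ with $i<j$. Then $x_{k+1}$ lies in a parallelogram of area at most $C\ep^2/\eta$. Since $i\le k-2$ and $M_k$ fails, this parallelogram is at distance at least $\eta/2$ from $x_k$. By \eqref{dens} the probability is at most $C\ep^2/\eta^2$.
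\end{itemize}
This completes c).

\emph{Proof of} d). Outside $N_k$, the only pathological events of smaller step which can occur are the $I_{j,k-1}$. Each of them implies $M_k$, so they are excluded if $J_k'$ occurs. If $J'_k$ does not occur, the event of $\cE$ is $D_k\setminus D_{k-1}$ and $R^*_{k-1,k}$ occurs. Then $I_{k-2,k-1}\subset D_{k-1}$ is excluded by definition. For $j\le k-3$ we have $\dist(x_{k-1},\Lambda_j)\ge\eta$, so $I^*_{j,k-1}$ forces $\ell_{k-1}\ge\eta/2$. By \eqref{b3} and \eqref{b1}, the probability that this happens together with $R^*_{k-1,k}$ is $\lesssim\ep\cdot\ep/\eta$.
\end{proof}

\subsection{The trajectory after the first pathological event}

Suppose that $k$ is the first step at which a pathological event occurs. Then $X$ agrees with $Y$ up to time $\tau_k$, including the reflection at that time, and the disks in place are $B_1,\dots,B_k$. Let $\Gamma(s)$, $s\ge0$, be the billiard trajectory among these disks which starts from $(x_k,v_k)$. It is $\F_k$-measurable, and $X(\tau_k+s)=\Gamma(s)$ until the next accepted mark.

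\begin{lemma}\label{lem:path}
Outside a negligible event, if $k\le n$ is the first step at which a pathological event occurs, then one of the following holds.
\begin{itemize}
\item[I)] $\ell_{k-1}>\ep\eta^{-3}$, and $\Gamma$ has at most one reflection. If it has one, its final velocity is transversal to $v_0,\dots,v_k$.
\item[II)] $\ell_{k-1}\le\ep\eta^{-3}$, and $\Gamma$ is reflected only by $B_{k-1}$ and $B_k$, at least once and at most $\eta^{-7}$ times. Its final velocity $w$ satisfies $|w\wedge v_j|\ge\ep^{1/2}$ for $j\le k-2$.
\end{itemize}
\end{lemma}

\begin{proof}
We assume the conclusions of Lemma \ref{lem:geom}.

Let $\ell_{k-1}>\ep\eta^{-3}$. Then $x_0,\dots,x_k$ have mutual distances at least $\ep\eta^{-3}$. Suppose that $\Gamma$ is first reflected by $B_j$, $j<k$, with outgoing velocity $w$. Let $\Omega$ be the set of directions $w$ such that $|w\wedge u|\le4\eta^3$, where $u$ is one of $v_0,\dots,v_{k-1}$ or the direction of one of the vectors $x_i-x_j$, with $i\le k$ and $i\ne j$. This set is $\F_k^-$-measurable, and $|\Omega|\lesssim\eta^3$. If $w\notin\Omega$, the reflected ray meets no further disk and $w$ is transversal to $v_0,\dots,v_{k-1}$. It is also transversal to $v_k$, because the sine of the angle between $v_k$ and $x_j-x_k$ is at most $2\eta^3$. By Lemma \ref{lem:one} and \eqref{b2}, the probability of a reflection by $B_j$ with $w\in\Omega$ is
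\[
\lesssim\eta^3\,\EE\min\{1,\ep/|x_k-x_j|\}\lesssim\ep\eta^3.
\]

Now let $\ell_{k-1}\le\ep\eta^{-3}$. Then $M_k$ occurs, so $J_k'$ does not. Hence the pathological event is $R_{k-1,k}$, and $k\ge2$. We condition on $\F_{k-2}$. By \eqref{jac}, the law of $(c_{k-1},c_k)$ is bounded by $\mu_\ep^2\,dc_{k-1}dc_k$. We write
\[
c_{k-1}=x_{k-2}+(\lambda+ib)v_{k-2},\qquad c_k=c_{k-1}+z,
\]
where $0\le\lambda\le n+1$, $|b|\le\ep$ and $|z|\le2\ep\eta^{-3}$. There is no earlier pathological event, and $\ell_{k-2}\ge\eta$. Therefore $\Sigma_{k-2}$, prolonged backwards, and $\Sigma_{k-1}$ are the beginning of a scattering trajectory for the two disks $B_{k-1},B_k$. For fixed $\lambda$ and $z$, changing $b$ amounts to changing the impact parameter of this trajectory.

Integrating over the argument of $z$ amounts to integrating over the incoming direction. So, by Lemma \ref{lem:two} a) and Markov's inequality, the probability of more than $\eta^{-7}$ reflections is
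\[
\lesssim\mu_\ep^2\,(\ep\eta^{-3})^2\,\ep\,\eta^{7}\lesssim\ep\eta.
\]
Put $y=x_{k-2}+\lambda v_{k-2}$. Let $\Omega$ now be the set of directions $w$ such that $|w\wedge u|<\ep^{1/2}$, where $u$ is one of the $v_j$ or the direction of one of the $x_j-y$, with $j\le k-2$. This set does not depend on $b$, and $|\Omega|\lesssim\ep^{1/2}$. The reflections alternate between the two disks, so the itinerary is determined by their number. By Lemma \ref{lem:two} b), the probability of at most $\eta^{-7}$ reflections with final velocity in $\Omega$ is
\[
\lesssim\mu_\ep^2\,(\ep\eta^{-3})^2\,\eta^{-7}\,\ep\,\ep^{1/2}\lesssim\ep^{3/2}\eta^{-13},
\]
which is negligible. All these reflections take place within distance $C\ep\eta^{-3}$ of $y$, whereas $x_0,\dots,x_{k-2}$ are at distance at least $\eta/2$ from $y$. Since $C\ep\eta^{-4}<\ep^{1/2}$, an outgoing ray whose direction is not in $\Omega$ meets none of the other disks. This gives II).
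\end{proof}

We call the mark $l$ \emph{safe} if $X(\tau_l)$ is at distance at least $\ep^{1/2}$ from all the centers accepted before it. This event belongs to $\F_l^-$. The next lemma holds whatever the past of $X$ is.

\begin{lemma}\label{lem:rec}
Let $l\le n$. Given $\F_l^-$, the probability that the mark $l$ is safe and accepted, and that $X$ has a recollision or a rejection in $(\tau_l,\min\{t,\tau_n\}]$, is $\lesssim\ep^{1/2}$.
\end{lemma}

\begin{proof}
Suppose that the mark $l$ is safe and $\tau_l\le t$. Consider the ray from $X(\tau_l)$ in the direction $\zeta(p_l)V(\tau_l^-)$. It meets one of the earlier disks with conditional probability at most $Cn\ep^{1/2}$. Its point $y$ at distance $\ell_l$ has density at most $C/|y-X(\tau_l)|$, so it falls in a given set $U$ with probability at most $C|U|^{1/2}$. We take for $U$ the union of the $2\ep$-neighborhood of $X([0,\tau_l])$ and of the balls of radius $2\ep^{1/2}$ around $X(\tau_l)$ and around the earlier centers. The path has length at most $t\le n$, so $|U|\le Cn\ep$.

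Thus, outside an event of conditional probability $Cn\ep^{1/2}$, the acceptance of the mark $l$ implies that there is no recollision before $\tau_{l+1}$, that the mark $l+1$ is safe, and that it is accepted whatever $p_{l+1}$ is. We iterate this at most $n$ times.
\end{proof}

\subsection{Conclusion}

Let $G_k\in\F_k$ be the following event: no pathological event has step less than $k$, and either II) holds, or I) holds with $v_k$ transversal to $v_0,\dots,v_{k-2}$. On $G_k$ we define a set $\Delta$ of \emph{risky times}. It consists of those $s>0$ for which $\Gamma(s)$ is
\begin{itemize}
\item within distance $\ep^{1/2}$ of one of $c_1,\dots,c_k$, or
\item within distance $2\ep$ of one of $\Sigma_0,\dots,\Sigma_{k-1}$ or of an earlier segment of $\Gamma$.
\end{itemize}
We make one exception. In case I), if $v_k$ is not transversal to $v_{k-1}$, the flight $\Sigma_{k-1}$ is disregarded while $\Gamma$ runs along its first segment.

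The set $\Delta$ is $\F_k$-measurable, and
\begin{equation}\label{risky}
|\Delta|\lesssim\ep^{1/2}.
\end{equation}
Indeed, in case I) the path $\Gamma$ has at most two segments, and each crossing that we count is transversal and lasts at most $4\ep\eta^{-3}$. In case II), $\Sigma_{k-1}$ and the bounded segments of $\Gamma$ lie within $C\ep\eta^{-3}$ of $c_k$, and their total length is at most $C\ep\eta^{-10}$. The final ray spends a time at most $4\ep^{1/2}$ near each of the flights $\Sigma_0,\dots,\Sigma_{k-2}$.

We now discard three more events, each of probability $\lesssim\ep^{3/2}$.
\begin{itemize}
\item $G_k\cap J_k$ occurs, and a mark of index at least $k+2$ falls in $\tau_k+\Delta$. Here we use \eqref{risky} and the fact that $J_k\in\F_{k+1}^-$ has probability $\lesssim\ep$.
\item $G_k$ occurs, $\Gamma$ has a reflection, and $\ell_k\in\Delta$. Here we use that a reflection implies one of the events $R^*_{jk}\in\F_k$.
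\item $J_k$ occurs, and a safe accepted mark $l>k$ is followed by a recollision or a rejection before time $t$. Here we use Lemma \ref{lem:rec} and $J_k\in\F_l^-$.
\end{itemize}
We claim that, outside all the negligible events introduced so far,
\begin{equation}\label{ident}
V(t)^m-W(t)^m=\sum_{A\in\cE}\mathbf 1_A\big(W^A(t)^m-W(t)^m\big).
\end{equation}

Steps larger than $n$ do not contribute, since $\tau_n>t$. If no pathological event has step at most $n$, both sides vanish. Otherwise let $k$ be the first step at which one occurs. By Lemma \ref{lem:geom} c) and d), exactly one event $A\in\cE$ of step at most $n$ occurs, and its step is $k$. We have to show that $V=W^A$ on $[0,t]$.

By Lemmas \ref{lem:geom} and \ref{lem:path}, $G_k$ holds. If $\Gamma$ has a reflection, no mark falls at a risky time. If it has none, the pathological event is an interference, so the mark $k+1$ is rejected, and no later mark falls at a risky time. In both cases the first accepted mark after $\tau_k$ is safe. Hence $X$ has no recollision and no rejection between that mark and time $t$. It remains to compare $X$ with the corrected flight up to that mark. Note that a mark at a time which is not risky can be rejected only because of $\Sigma_{k-1}$, and only in the exceptional situation described above.

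Suppose that $A$ has span at least two. By Lemma \ref{lem:geom} c), the exceptional situation does not arise, and only one starred event of step $k$ occurs. If $A=R_{jk}$, the particle is reflected once, by $B_j$, and then accepts the mark $k+1$. If $A=I_{jk}$, it is not reflected, it rejects the mark $k+1$, and it accepts the mark $k+2$. This is what the corrected flight does.

Suppose that $A=D_k\setminus D_{k-1}$. By Lemma \ref{lem:geom} c), no starred event of step $k$ and span at least two occurs. So $\Gamma$ is reflected only by $B_{k-1}$ and $B_k$. A mark is rejected exactly when its disk meets $\Sigma_{k-1}$, and this can happen only on the first segment of $\Gamma$. All these reflections and rejections take place before time $\tau_k+\ell_{k-1}+1$. Again this is what the corrected flight does, and \eqref{ident} is proved.

Both sides of \eqref{ident} are always bounded by $C(1+\mathcal N^2)$, where $\mathcal N$ is the number of marks in $[0,t]$. The expectation of this bound on $\{\mathcal N\ge n\}$ is smaller than any power of $\ep$. We multiply \eqref{ident} by $\bar v_0^{\,m}$, take expectations and use \eqref{markov}. The error is $\lesssim\ep\eta^{1/3}$, which is at most $\ep^{1+1/200}$ by the choice of $\delta_0$. \qed

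\section{Proof of Propositions \ref{prop:2} and \ref{prop:3}}\label{sec:loops}

\subsection{Short loops}

Let $\Psi_k(t)$ be the sum of $\Phi_A(t)$ over the short events of step $k$. There are at most $2r$ of them, and each is contained in $J_k$. At the stopping time
\[
T_k=\tau_{k+1}+\ell_{k-1}+1\le2\tau_{k+1}+1
\]
the event $A$ is decided and the correction is over. We apply \eqref{markov} at time $T_k$ to both flights. Since $\gamma_m\ge1$, we get
\[
|\Psi_k(t)|\le C\,\EE\big[\mathbf 1_{J_k}e^{-(t-T_k)_+}\big]\le Ce^{-t/4}\,\EE\big[\mathbf 1_{J_k}e^{\tau_{k+1}/2}\big].
\]
The last expectation is $2^{k+1}$ times the probability of $J_k$ when $\ell_0,\dots,\ell_k$ are exponential variables of rate $1/2$. The bounds \eqref{b1}--\eqref{b3} hold for that law too, with the same proof. Therefore
\begin{equation}\label{psi}
|\Psi_k(t)|\le C\ep|\log\ep|\,e^{-t/4}\qquad\text{for }k\le r.
\end{equation}

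Now let $k=q+r$ with $q\ge1$. The short events of step $k$, and their corrections, depend only on the random flight after time $\tau_q$, and they are covariant under rigid motions. Hence
\[
\Psi_{q+r}(t)=\EE\big[(\bar v_0v_q)^m\,\Psi_r(t-\tau_q)\,\mathbf 1_{\tau_q\le t}\big].
\]
The sum over $q$ is a sum over the points of a Poisson process. By \eqref{markov} it equals
\[
(1-\gamma_m)\int_0^te^{-\gamma_ms}\,\Psi_r(t-s)\,ds.
\]
Together with \eqref{psi}, this proves Proposition \ref{prop:2}. \qed

\subsection{Long loops}

Consider a random flight which starts from the origin with velocity $v$. Let $G_s(v;x,w)\,dx\,dw$ be the probability that at time $s$ it has had at least $r$ collisions and is found in $dx\,dw$, where $dw$ is the arc length on $S_1$. By Lemma \ref{lem:G}, $G$ is continuous, and $G$ and $\nabla_xG$ are bounded. The same holds if the first or the last free flight is omitted. The densities below can therefore be evaluated pointwise.

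A long event consists of two visits to the same disk, with at least $r$ marks strictly between them. Let $s_1$ and $s_1+s$ be the times of the two visits, $u$ and $w$ the incoming velocities, and $p$ and $p'$ the impact parameters divided by $\ep$. The displacement of the particle between the visits is
\[
z=\ep\nu(u,p)-\ep\nu(w,p').
\]
Only $s_1+s\le t$ contributes to $\Phi_A(t)$.

For a recollision, the first visit is a mark. It has intensity $\frac12\,dp\,ds_1$, and it turns the velocity into $\zeta(p)u$. The second visit is the entry of a free flight into the disk. That flight starts from a point $c-\ep\nu(w,p')-lw$, where $c$ is the center and $l>0$, and the area element of such points is $\ep\,dp'\,dl$. After integration over $l$, the second visit has intensity
\[
G_s(\zeta(p)u;z,w)\,\ep\,dp'\,dw\,ds.
\]
Just after it, the corrected velocity is $\zeta(p')w$ and the uncorrected one is $w$.

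For an interference, the first visit is the entry of a flight into the disk proposed by a later mark. By \eqref{jac}, integrating over the center of this disk amounts to integrating $\ep\,dp\,ds_1$ along the flight. The flight times are memoryless, so after time $s_1$ we have a random flight with the unchanged initial velocity $u$. The second visit is a mark, and it has intensity
\[
G_s(u;z,w)\,\tfrac12\,dp'\,dw\,ds.
\]
Just after it, the corrected velocity is $w$ and the uncorrected one is $\zeta(p')w$.

We use \eqref{markov} before the first visit and after the second one, and we rotate $u$ to $1$. This produces the factor $e^{-\gamma_ms_1}e^{-\gamma_m(t-s_1-s)}$. Integrating over $s_1\in(0,t-s)$ and adding the two contributions, we obtain the exact formula
\begin{multline*}
\sum_{A\ \mathrm{long}}\Phi_A(t)=\frac\ep2\int_0^tds\,(t-s)e^{-\gamma_m(t-s)}\int_{-1}^1dp\int_{-1}^1dp'\int_{S_1}dw\\
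\times\big[G_s(\zeta(p);z,w)-G_s(1;z,w)\big]\big(\zeta(p')^m-1\big)w^m,
\end{multline*}
with $z=\ep\nu(1,p)-\ep\nu(w,p')$. Since $|z|\le2\ep$, we may replace $z$ by $0$ at the price of an error $O(\ep^2)$. Set
\begin{equation}\label{defg}
g(s)=\int_{S_1}G_s(1;0,w)\,w^m\,dw.
\end{equation}
By rotation invariance, $\int G_s(v;0,w)w^m\,dw=v^mg(s)$. Moreover $\int_{-1}^1(\zeta(p)^m-1)\,dp=-2\gamma_m$. Hence
\[
\sum_{A\ \mathrm{long}}\Phi_A(t)=2\ep\,\gamma_m^2\int_0^t(t-s)e^{-\gamma_m(t-s)}g(s)\,ds+O(\ep^2).
\]
This is the ring term of \cite{LW,EW}, restricted to loops with at least $r$ collisions. The function $\gamma_m^2se^{-\gamma_ms}$ is a probability density with an exponential tail. By Lemma \ref{lem:G}, $g$ is bounded and $2g(s)=a_ms^{-m-1}+O(s^{-m-2})$ for $s\ge1$. Proposition \ref{prop:3} follows. \qed

\appendix

\section{Scattering by one and two disks}

\begin{lemma}\label{lem:one}
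Let $x$ be at distance $d\ge4\ep$ from the center of a disk of radius $\ep$, and let $\Omega\subset S_1$. The directions of the rays from $x$ which are reflected by the disk with outgoing velocity in $\Omega$ form a set of measure at most $\ep|\Omega|/d$.
\end{lemma}

\begin{proof}
We measure angles from the direction of the center. The ray with angle $\psi$, where $|\psi|<\arcsin(\ep/d)$, leaves the disk with angle $\pi+\psi-2\arcsin(d\sin\psi/\ep)$. The derivative of this function is at most $1-2d\cos\psi/\ep\le-d/\ep$, and its range has length less than $2\pi$.
\end{proof}

Now consider two disks of radius $\ep$, which may overlap. A trajectory coming from infinity is labeled by its incoming direction $\theta$ and its impact parameter $b$. Its itinerary is the sequence of the disks by which it is reflected. We disregard the null set of trajectories with a tangency or a corner hit. The arguments below are classical in the theory of dispersing billiards, see \cite{CM,PS}.

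\begin{lemma}\label{lem:two}
\begin{itemize}
\item[a)] If $\mathcal K(\theta,b)$ is the number of reflections, then $\iint\mathcal K\,d\theta\,db\le8\pi\ep$.
\item[b)] Fix $\theta$, a finite nonempty itinerary, and $\Omega\subset S_1$. The impact parameters of the trajectories which have this itinerary and final velocity in $\Omega$ form a set of measure at most $\ep|\Omega|/2$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Let $\sigma$ be the arc length on the boundary and $\phi$ the angle of incidence. For each $j$, the map from $(\theta,b)$ to the $j$-th reflection is injective and sends $d\theta\,db$ to $\cos\phi\,d\phi\,d\sigma$. These maps have disjoint images. The total mass of $\cos\phi\,d\phi\,d\sigma$ is twice the perimeter, hence at most $8\pi\ep$.

b) Follow an infinitesimal beam of width $h\,db$ and opening angle $\alpha\,db$. Initially $h=1$ and $\alpha=0$. A free flight of length $l$ adds $l\alpha$ to $h$, and a reflection adds $2h/(\ep\cos\phi)$ to $\alpha$. So the derivative of the final direction with respect to $b$ has modulus at least $2/\ep$. It remains to show that, for a given itinerary, the final direction determines $b$.

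Take two trajectories with the same itinerary, with reflection points $q_i,q_i'$ for $1\le i\le L$ and velocities $u_i,u_i'$ for $0\le i\le L$. Suppose that $u_0=u_0'$ and $u_L=u_L'$. The vector $u_i-u_{i-1}$ is a positive multiple of the outer normal at $q_i$, and $q_i'$ lies on the same circle as $q_i$. Hence $(u_i-u_{i-1})\cdot(q_i-q_i')\ge0$, with equality only if $q_i=q_i'$. The same holds with the two trajectories exchanged. We add all these inequalities and sum by parts. With $l_i=|q_{i+1}-q_i|$ and $l_i'=|q'_{i+1}-q'_i|$, we find
\[
0\le-\sum_{i=1}^{L-1}(u_i-u_i')\cdot(l_iu_i-l_i'u_i')=-\sum_{i=1}^{L-1}(l_i+l_i')(1-u_i\cdot u_i')\le0.
\]
So all the inequalities are equalities, and the two trajectories coincide.
\end{proof}

\section{The return density}

\begin{lemma}\label{lem:G}
For $r=18$ the density $G_s(v;x,w)$ is continuous, and $G$ and $\nabla_xG$ are bounded uniformly in all the variables. The same is true if the first or the last free flight is omitted. The function \eqref{defg} satisfies
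\[
g(s)=\tfrac12a_m\,s^{-m-1}+O(s^{-m-2}),\qquad s\ge1.
\]
\end{lemma}

\begin{proof}
We work in $L^2(S_1)$ with the normalized measure, and we write $e_l(v)=v^l$. Let $K$ be the convolution with $\frac14|\sin(\theta/2)|$, so that $Ke_0=e_0$ and $Ke_l=(1-\gamma_{|l|})e_l$ for $l\ne0$. For $\xi\in\R^2$, let $E_s$ be the multiplication by $e^{is\xi\cdot v}$. The Fourier transform in $x$ of the transition probability of the random flight is the contraction semigroup
\[
P_s(\xi)=e^{s(i\xi\cdot v+K-1)}=\sum_{j\ge0}P_s^{(j)},\qquad
P_s^{(j)}=e^{-s}\int_{s_0+\dots+s_j=s}E_{s_0}KE_{s_1}\cdots KE_{s_j}.
\]
The Fourier transform of $G_s$ is the integral kernel of
\begin{equation}\label{Pr}
P_s^{\ge r}=\sum_{j\ge r}P_s^{(j)}=\int_{s'+s''+s'''=s}P^{(r-2)}_{s'}\,K\,P_{s''}\,K\,P^{(0)}_{s'''}.
\end{equation}

\emph{Frequencies away from zero.} The kernel of $K$ is Lipschitz, so van der Corput's lemma gives
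\begin{equation}\label{vdc}
\|Ke^{iy\cdot v}K\|\le C(1+|y|)^{-1/2},\qquad y\in\R^2.
\end{equation}
This norm is continuous in $y$. It is less than one for $y\ne0$, because $K$ is compact and preserves the norm of constant functions only. So it is bounded away from one outside any neighborhood of $y=0$. Fix $\xi_0>0$. For $|\xi|\ge\xi_0$ it follows that $\|P_1^{(2)}\|\le e^{-1}/2-c$ with $c>0$. Since $\|P_1^{(j)}\|\le e^{-1}/j!$ for all $j$, we get $\|P_1(\xi)\|\le1-c$, and so $\|P_s(\xi)\|\le Ce^{-cs}$.

\emph{Regularity.} Besides those hidden in $P_{s''}$, there are $18$ factors $K$ in \eqref{Pr}. The leftmost one maps $L^2$ into $L^\infty$, and the rightmost one maps $L^1$ into $L^2$. We group the other $16$ into eight products $KE_{s_i}K$. By \eqref{vdc}, each of them, integrated against $e^{-s_i/2}ds_i$, gives a factor $C(1+|\xi|)^{-1/2}$. Therefore the kernel satisfies
\[
|P_s^{\ge r}(\xi)(v,w)|\le C(1+|\xi|)^{-4}\sup_{s''\le s}e^{-(s-s'')/2}\|P_{s''}(\xi)\|.
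\]
The right-hand side is at most $C(1+|\xi|)^{-4}$ for all $\xi$, and at most $C(1+|\xi|)^{-4}e^{-cs}$ for $|\xi|\ge\xi_0$. Fourier inversion gives the first assertion. The first and the last free flight were not used in this estimate, which gives the second one.

\emph{Asymptotics.} By Fourier inversion and rotation invariance,
\[
g(s)=\frac1{4\pi^2}\int_{\R^2}\langle e_m,P_s^{\ge r}(\xi)e_m\rangle\,d\xi,
\]
and the integrand depends only on $|\xi|$. The region $|\xi|\ge\xi_0$ contributes $O(e^{-cs})$. In the region $|\xi|\le\xi_0$ we may replace $P_s^{\ge r}$ by $P_s$, with an error $O(e^{-s/2})$.

Take $\xi=(y,0)$. The self-adjoint operator $K-1$ has the simple eigenvalue $0$, and the rest of its spectrum lies in $[-4/3,-1]$. If $\xi_0$ is small, analytic perturbation theory \cite{Ka} gives
\[
P_s(\xi)=e^{\lambda(y)s}\,\Pi(y)+O(e^{-s/2}),\qquad \Pi(y)f=\varphi\,\frac{\int\varphi f}{\int\varphi^2}.
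\]
Here $\varphi=\sum_l\varphi_le_l$ is the eigenfunction normalized by $\varphi_0=1$, and the form of $\Pi$ comes from the fact that the generator is equal to its transpose. The eigenvalue equation reads
\[
\varphi_{-l}=\varphi_l,\qquad \lambda=iy\,\varphi_1,\qquad (\lambda+\gamma_l)\varphi_l=\frac{iy}2(\varphi_{l-1}+\varphi_{l+1})\quad(l\ge1).
\]
The term of order $j$ in the perturbation series of $\varphi$ contains only harmonics with $|l|\le j$. Moreover $\varphi_l(-y)=(-1)^l\varphi_l(y)$. Hence
\[
\lambda=-\frac38y^2+O(y^4),\qquad \varphi_m=\frac{(iy/2)^m}{\gamma_1\cdots\gamma_m}\big(1+O(y^2)\big),
\]
and $\langle e_m,\Pi e_m\rangle=\varphi_m^2(1+O(y^2))$. We conclude that
\[
g(s)=\frac{(-1)^m}{4\pi^2\,4^m(\gamma_1\cdots\gamma_m)^2}\int_{\R^2}|\xi|^{2m}e^{-3|\xi|^2s/8}\,d\xi+O(s^{-m-2}).
\]
The integral equals $\pi\,m!\,(3s/8)^{-m-1}$, so the main term is $\frac12a_ms^{-m-1}$.
\end{proof}

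\end{document}
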